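\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}

\begin{document}

\title[Nowhere vanishing Jacobian determinant]{Sobolev maps with nowhere vanishing Jacobian determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $W^{1,n}$ map whose Jacobian determinant has a positive lower bound is open and discrete at every point outside an $\Hm^{n-1}$-null set, and we find the optimal dimension of the exceptional set for each Sobolev exponent. We deduce that a $W^{2,n}$ function whose Hessian determinant has a positive lower bound is locally convex as soon as its Hessian is positive definite on a set of positive measure. This fails for every smaller exponent. For $W^{2,2n-2}$ functions we show that the Hessian has constant index.
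\end{abstract}
\maketitle

\section{Introduction}

Let $n \geq 3$ and let $\Omega \subset \R^n$ be a domain. Following \cite{M1}, we call a function locally strictly positive if its essential infimum on each compact subset of $\Omega$ is positive. A map $f$ is open at $x$ if it sends every neighborhood of $x$ to a neighborhood of $f(x)$. Our main result is:

\begin{thm}\label{Main}
Let $f \in W^{1,p}_{loc}(\Omega;\,\R^n)$ with $n \leq p < n(n-1)$, and assume that $\det Df$ is locally strictly positive. Then there is a set $E \subset \R^n$ such that:
\begin{enumerate}[label=(\roman*)]
\item if $y \notin E$, then $f^{-1}(y)$ is discrete and $f$ is open at each of its points,
\item $E$ has zero $\frac{p}{n-1}$-capacity, and
\item $S := f^{-1}(E)$ has zero $\frac{p}{n}$-capacity.
\end{enumerate}
In particular $\Hm^{n-1}(S) = 0$, and
$$\dim_{\Hm} S \leq n - \frac{p}{n}, \qquad \dim_{\Hm} E \leq n - \frac{p}{n-1}.$$
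For no $p$ in this range can either bound be lowered.
\end{thm}

\noindent Such maps have continuous representatives, which we always use. For $p > n(n-1)$ one can take $E = \emptyset$ by \cite{MV}.

The index of a symmetric matrix is the number of its negative eigenvalues. Applying Theorem \ref{Main} to gradients we obtain:

\begin{thm}\label{Convex}
Let $u \in W^{2,n}_{loc}(\Omega)$, and assume that $\det D^2u$ is locally strictly positive. If $D^2u$ is positive definite on a set of positive measure, then $u$ is locally convex in $\Omega$. This is false in $C^1 \cap W^{2,p}$ for every $p < n$.
\end{thm}

\begin{thm}\label{Index}
Let $u \in W^{2,\,2n-2}_{loc}(\Omega)$, and assume that one of $\pm\det D^2u$ is locally strictly positive. Then the index of $D^2u$ is almost everywhere equal to a constant.
\end{thm}

\begin{rem}
Applied to $\pm u$, Theorem \ref{Convex} shows that the index is constant for $W^{2,n}$ functions when $n = 3$, and when $n = 4$ and the determinant is positive. In the remaining cases we do not know whether the exponent $2n-2$ can be lowered. It is not enough to assume $\det D^2u > 0$ almost everywhere, as the polynomial
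$$x_1^3(1+x_2^2) + x_3^2 + \dots + x_n^2$$
shows near the origin.
\end{rem}

\begin{rem}
If $u$ is as in Theorem \ref{Convex} and $\det D^2u$ is smooth, then $u$ is locally an Alexandrov solution of the Monge--Amp\`ere equation. It is therefore smooth outside a closed $\Hm^{n-1}$-null set by \cite{M2}, and smooth everywhere when $n = 3$ by \cite{CM}.
\end{rem}

Theorem \ref{Main} belongs to a line of work that begins with Reshetnyak's theorem: a nonconstant $W^{1,n}$ map with bounded dilatation $K = |Df|^n/\det Df$ is open and discrete. It suffices that $K \in L^1$ when $n = 2$ (Iwaniec--\v{S}ver\'ak \cite{IS}), and that $K \in L^t$ for some $t > n-1$ when $n \geq 3$ (Manfredi--Villamor \cite{MV}). When the determinant is bounded below, this gives the condition $p > n(n-1)$. Mooney \cite{M1} uses the result in this form to study homogeneous functions with nowhere vanishing Hessian determinant, and it is the source of the Sobolev exponent in his theorem.

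For smaller $p$, Ball \cite{B} showed that segments can collapse to points, and Hencl and Rajala \cite{HR} showed that this can happen even with $K \in L^{n-1}$. The results that we know in the range of Theorem \ref{Main} concern almost every point \cite{FG}, or estimate a single fiber, or require control of the multiplicity (see \cite{HK}, \cite{MST}). Theorem \ref{Main} estimates the union of all the bad fibers, with no hypothesis on the multiplicity. For $p = n$ it is a counterpart of the planar theorem of \cite{IS}, since in the plane an $\Hm^{n-1}$-null set cannot contain a collapsed continuum. It also shows that the almost everywhere injective deformations of nonlinear elasticity \cite{B} are injective on $\Omega \backslash S$ if they satisfy its hypotheses.

Theorems \ref{Convex} and \ref{Index} concern a problem of \v{S}ver\'ak. He proved the planar case of Theorem \ref{Convex} in \cite{S1}, and conjectured in \cite{S2} that the index is constant for $C^{1,1}$ functions in every dimension. Guerra and Tione \cite{GT} proved this conjecture, and its extension to quasiregular gradients, by applying critical groups to an open and discrete gradient map. With only a lower bound on the determinant, \cite{MV} makes that approach available for $p > n(n-1)$. It cannot reach $p = n$ when $n \geq 4$, because Pogorelov's example lies in $W^{2,p}$ for all $p < n(n-1)/2$ and its gradient collapses a segment (see also \cite{Z}). We show that the collapsed set is too small to let the index change.

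Section \ref{Preliminaries} collects the tools we need. In Section \ref{Proof} we prove Theorem \ref{Main}. The main point is that the logarithm of the multiplicity of $f$, composed with $f$, satisfies a $W^{1,\,p/n}$ estimate. In Section \ref{Hessians} we prove Theorems \ref{Convex} and \ref{Index}. The use of Morse theory there follows \cite{S2} and \cite{GT}, and the last step is modeled on the \v{C}ernavski\u{\i}--V\"ais\"al\"a theorem that a branch set cannot separate \cite{V}. Section \ref{Examples} contains the examples that show sharpness.

\section{Preliminaries}\label{Preliminaries}

In this section and the next, $f$ is as in Theorem \ref{Main}, and
$$J := \det Df, \qquad q := \frac{p}{n-1} \in (1,\,n), \qquad s := \frac{p}{n}.$$
Note that $\frac1s = \frac1p + \frac1q$.

A $W^{1,n}_{loc}$ map with $J > 0$ almost everywhere is continuous, is differentiable almost everywhere, and sends null sets to null sets (see \cite{HK}). It satisfies the area formula
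\begin{equation}\label{Area}
\int_{\Omega} g\,J\,dx = \int_{\R^n} \sum_{x \in f^{-1}(y)} g(x)\,dy
\end{equation}
for measurable $g \geq 0$, so preimages of null sets are also null. We call $x$ \emph{regular} if $f$ is differentiable at $x$ and $J(x) > 0$. We call $y$ \emph{generic} if all of its preimages are regular. Almost every $y$ is generic.

A regular point is isolated in its fiber and has local degree one. Hence, if $D \Subset \Omega$ is open and $V$ is a ball that misses $f(\partial D)$, then
\begin{equation}\label{Degree}
\#\left(D \cap f^{-1}(y)\right) = \deg(f,\,D,\,V) \quad \text{for generic } y \in V.
\end{equation}
If $f(D)$ meets $V$, then $D \cap f^{-1}(V)$ has positive measure. In that case the degree is positive and $V \subset f(D)$.

The following lemma is a version of a well-known property of multiplicity functions.

\begin{lem}\label{Mult}
Let $\eta \in C^{\infty}_c(\Omega)$ be nonnegative. Then
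$$v(y) := \Big(\sum_{x \in f^{-1}(y)} \eta^q(x)\Big)^{1/q}$$
belongs to $W^{1,q}(\R^n)$.
\end{lem}

\begin{proof}
By (\ref{Area}) the function $N := v^q$ is integrable. For $\Phi \in C^{\infty}_c(\R^n;\,\R^n)$, the identity
$$\operatorname{div}\left(\operatorname{adj}(Df)\,\Phi(f)\right) = J\,(\operatorname{div}\Phi)(f)$$
holds in the sense of distributions, by smooth approximation in $W^{1,n}$. Testing it with $\eta^q$ and using (\ref{Area}), we see that $N \in W^{1,1}$ and
$$\nabla N(y) = \sum_{x \in f^{-1}(y)} q\,\eta^{q-1}\,(Df^{-1})^T\,\nabla \eta,$$
where $Df^{-1}$ is the inverse matrix. By H\"older's inequality,
$$|\nabla N| \leq qN^{1-1/q}P^{1/q}, \qquad P(y) := \sum_{x \in f^{-1}(y)} |\nabla \eta|^q\,|Df^{-1}|^q.$$
Since $|Df^{-1}| \leq |Df|^{n-1}/J$, we have
\begin{equation}\label{InverseEnergy}
\int_{\R^n} P\,dy \leq \int_{\Omega} |\nabla \eta|^q\,|Df|^{q(n-1)}\,J^{1-q}\,dx < \infty.
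\end{equation}
The gradient of $(N+\epsilon)^{1/q}$ is bounded by $P^{1/q}$, and we let $\epsilon \rightarrow 0$.
\end{proof}

For $1 \leq t < n$, the $t$-capacity of a compact set $A$ is the infimum of $\|\phi\|^t_{W^{1,t}(\R^n)}$ over continuous, compactly supported $\phi \in W^{1,t}$ with $\phi \geq 1$ on $A$. It is extended to open sets from inside, and then to all sets from outside. It is countably subadditive, and we use the following standard facts (see \cite{EG}).
\begin{enumerate}[label=(C\arabic*)]
\item An $\Hm^{n-t}$-null set has zero $t$-capacity. A set of zero $t$-capacity is $\Hm^{n-1}$-null and has Hausdorff dimension at most $n-t$.
\item If $v \in W^{1,q}(\R^n)$, then $\int_{B_{\epsilon}(y)} |v|^q = O(\epsilon^n)$ as $\epsilon \rightarrow 0$, for all $y$ outside a set of zero $q$-capacity.
\item If $E$ has zero $q$-capacity, then there are a nonnegative $h \in W^{1,q}(\R^n)$ and open sets $O_L \supset E$, $L \in \mathbb{N}$, with $h \geq L$ almost everywhere in $O_L$.
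\item If $g \in L^1(\R^n)$ and $0 < a < n$, then $\int_{B_{\epsilon}(y)} |g| = o(\epsilon^a)$ for $\Hm^a$-almost every $y$.
\end{enumerate}
We also recall that a relatively closed $\Hm^{n-1}$-null set does not disconnect a domain.

Finally, we need two facts about critical groups of $C^1$ functions.

\begin{thm}[see \cite{C}, \cite{CG}]\label{Morse}
Let $B$ be a ball centered at $x_0$, and assume that $x_0$ is the only critical point of $w \in C^1(\overline{B})$. Let $b_k$ be the rank of the $k^{th}$ critical group of $w$ at $x_0$.
\begin{enumerate}[label=(\roman*)]
\item If a smooth Morse function is sufficiently close to $w$ in $C^1(\overline{B})$ and has $m_k$ critical points of index $k$ in $B$, then
$$\sum_k m_kt^k = \sum_k b_kt^k + (1+t)Q(t),$$
where $Q$ is a polynomial with nonnegative coefficients.
\item If $b_0 \neq 0$, then $x_0$ is a local minimum and $b_k = 0$ for all $k \geq 1$.
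\end{enumerate}
\end{thm}

\section{Proof of Theorem \ref{Main}}\label{Proof}

We first show that large fibers cost energy. Only the case $j = 1$ is needed for Theorem \ref{Main}.

\begin{lem}\label{Fibers}
Let $B \Subset \Omega$ be a ball, let $1 \leq j \leq n-1$, and put $q_j := \frac{pj}{n-j}$. Let $Y_j$ be the set of $y \in \R^n$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|B \cap f^{-1}(B_{\epsilon}(y))| = O(\epsilon^n)$ as $\epsilon \rightarrow 0$, and
\item the projection of $B \cap f^{-1}(y)$ to some $j$-dimensional coordinate plane has positive measure.
\end{enumerate}
Then $\Hm^{n-q_j}(Y_j) = 0$ if $q_j < n$, and $Y_j$ is empty otherwise.
\end{lem}

\begin{proof}
Fix $y \in Y_j$. Choose a compact set $F \subset B \cap f^{-1}(y)$ and a coordinate projection $\pi$ to $\R^j$ with $|\pi(F)| > 0$. Constants in this proof may depend on $y$, but not on $\epsilon$. Let
$$A := B \cap f^{-1}(B_{\epsilon}(y)), \qquad A_t := A \cap \pi^{-1}(t), \qquad w := (\epsilon - |f-y|)_+.$$
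For $t$ in a subset of $\pi(F)$ with at least half of its measure, we have $\Hm^{n-j}(A_t) \leq C|A|$. For such $t$, consider a disk in $\pi^{-1}(t)$ that is centered at a point of $F$ and has radius $C'|A|^{\frac{1}{n-j}}$, with $C'$ large. It lies in $B$ when $\epsilon$ is small, and it is not contained in $A_t$. Thus $w$ takes both of the values $\epsilon$ and $0$ on this disk. Since $p > n-j$, Morrey's inequality gives
$$\epsilon^p \leq C\,|A|^{\frac{p}{n-j}-1}\int_{A_t} |Df|^p\,d\Hm^{n-j}$$
for almost every such $t$. Integrating in $t$ we get
\begin{equation}\label{Cost}
\int_A |Df|^p\,dx \geq c\,\epsilon^p\,|A|^{1-\frac{p}{n-j}}.
\end{equation}
By (a), the right side is at least $c\,\epsilon^{n-q_j}$.

The left side of (\ref{Cost}) is $\mu(B_{\epsilon}(y))$, where $\mu$ is the push-forward of $\chi_B|Df|^p\,dx$ by $f$. This measure is finite. It is absolutely continuous because preimages of null sets are null. The lemma now follows from (C4) if $q_j < n$, and from $\mu(\{y\}) = 0$ otherwise.
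\end{proof}

The next lemma is the key step. If $f$ had bounded multiplicity, it would follow from H\"older's inequality. In general, the idea is that the multiplicity $v^q$ which comes from the area formula is cancelled by differentiating $\log v$. The mollification we use to justify this is of a kind familiar from density theorems in weighted Sobolev spaces (see e.g. \cite{CF}).

\begin{lem}\label{Transfer}
If $E \subset \R^n$ has zero $q$-capacity, then $f^{-1}(E)$ has zero $s$-capacity.
\end{lem}

\begin{proof}
Fix balls $B' \Subset B \Subset \Omega$. Let $v$ be as in Lemma \ref{Mult} with $\eta = 1$ on $B$, let $h$ and $O_L$ be as in (C3), and put $g := v + h$. Let $\rho$ be the multiple of $e^{-\sqrt{1+|y|^2}}$ with integral one, and for $\tau > 0$ define
$$g_{\tau} := g * \left(\tau^{-n}\rho(\cdot/\tau)\right), \qquad \psi_{\tau} := \log(1 + g_{\tau}).$$
Constants below are independent of $\tau$ and $L$.

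Since $|\nabla \rho| \leq \rho$, we have $|\nabla g_{\tau}| \leq g_{\tau}/\tau$. Using $v \leq g_{\tau} + |g - g_{\tau}|$ we obtain
$$v\,|\nabla \psi_{\tau}| \leq |\nabla g_{\tau}| + \frac{|g - g_{\tau}|}{\tau}.$$
The $L^q$ norm of the right side is at most $C\|\nabla g\|_{L^q}$. The area formula therefore gives
$$\int_B |(\nabla \psi_{\tau})(f)|^q\,J\,dx \leq \int_{\R^n} v^q\,|\nabla \psi_{\tau}|^q\,dy \leq C.$$
By H\"older's inequality and the lower bound on $J$,
\begin{equation}\label{Key}
\|\nabla(\psi_{\tau} \circ f)\|_{L^s(B)} \leq \|(\nabla \psi_{\tau})(f)\|_{L^q(B)}\,\|Df\|_{L^p(B)} \leq C.
\end{equation}
Moreover, $|\{g_{\tau} > \lambda\}| \leq C\lambda^{-q}$ and
\begin{equation}\label{Half}
|B \cap \{g_{\tau} \circ f > \lambda\}| \leq C\int_{\{g_{\tau} > \lambda\}} v^q\,dy.
\end{equation}
Hence there is a $\lambda$, independent of $\tau$, such that $g_{\tau} \circ f \leq \lambda$ on half of $B$. By (\ref{Key}) and the Poincar\'e inequality, the functions $\psi_{\tau} \circ f$ are bounded in $W^{1,s}(B)$.

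Now let $A$ be a compact subset of the open set $B' \cap f^{-1}(O_L)$. For small $\tau$ we have $g_{\tau} \geq L/2$ on $f(A)$. Multiplying $\psi_{\tau} \circ f$ by a fixed cutoff function, we see that the $s$-capacity of $A$ is at most $C\,(\log(1+L/2))^{-s}$. The same bound follows for $B' \cap f^{-1}(O_L)$, which contains $B' \cap f^{-1}(E)$. Letting $L \rightarrow \infty$ and covering $\Omega$ by countably many balls $B'$ finishes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Fix a ball $B \Subset \Omega$, and let $v$ be as in Lemma \ref{Mult} with $\eta = 1$ on $B$. Let $E_B$ be the union of $Y_1$ and the exceptional set for $v$ in (C2). Since $q_1 = q$, Lemma \ref{Fibers} and (C1) show that $E_B$ has zero $q$-capacity.

Let $y \notin E_B$ and $F := B \cap f^{-1}(y)$. By the area formula,
$$|B \cap f^{-1}(B_{\epsilon}(y))| \leq C\int_{B_{\epsilon}(y)} v^q = O(\epsilon^n).$$
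Since $y \notin Y_1$, the projections of $F$ to the coordinate axes are null. Each $x \in F$ thus lies in arbitrarily small open boxes $D \Subset B$ whose boundaries miss $F$. By (\ref{Degree}) and the sentences after it, $f(D)$ contains a ball $V$ centered at $y$. Hence $f$ is open at $x$.

If $F$ contains $m$ distinct points, we can choose disjoint boxes around them and conclude that $v^q \geq m$ almost everywhere near $y$. The averages of $v^q$ on small balls around $y$ are bounded, so $F$ is finite.

Let $E$ be the union of the sets $E_B$ over countably many balls that cover $\Omega$. Then (i) and (ii) hold, and (iii) follows from Lemma \ref{Transfer}. The measure and dimension bounds follow from (C1). Their optimality is shown in Section \ref{Examples}.
\end{proof}

\begin{rem}
The lower bound on $J$ can be replaced by the conditions $J > 0$ almost everywhere and $1/J \in L^r_{loc}$, where
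$$\frac{1}{n-1} < \frac{1}{s} := \frac{n}{p} + \frac{1}{r} \leq 1.$$
Then (i) holds with $E$ of zero $q$-capacity and $S$ of zero $s$-capacity, where now $q := (1+\frac1r)/(\frac{n-1}{p} + \frac1r) \in (1,\,n)$. Only three changes are needed. First, (\ref{InverseEnergy}) is finite because $\frac{q(n-1)}{p} + \frac{q-1}{r} = 1$. Second, in (\ref{Key}) we use H\"older's inequality with $\frac1s = \frac1q + \frac1p + \frac{1}{qr}$. Third, we estimate volumes, in (\ref{Cost}) and (\ref{Half}), by $|A|^{r+1} \leq (\int_A J)^r\int_A J^{-r}$. We accordingly replace (a) by $\int_A J = O(\epsilon^n)$ and define $\mu$ using $|Df|^p + J^{-r}$. For $j = 1$ this again gives $\mu(B_{\epsilon}(y)) \geq c\,\epsilon^{n-q}$.
\end{rem}

\section{Proofs of Theorems \ref{Convex} and \ref{Index}}\label{Hessians}

Let $u \in W^{2,p}_{loc}(\Omega)$, where $p = n$ for Theorem \ref{Convex} and $p = 2n-2$ for Theorem \ref{Index}, and put $f := Du$. If the determinant is negative, we apply the previous sections to $f$ followed by a reflection. This changes only the signs of degrees, so we do not distinguish the two maps. In either case $u \in C^1$, and we have the sets $E$ and $S$ of Theorem \ref{Main}.

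Let $G_k$ be the set of regular points at which $D^2u$ has index $k$. Because the determinant has a fixed sign, all the indices that occur have the same parity. Let $\Sigma_k$ be the set of points that have no neighborhood in which $\chi_{G_k}$ is almost everywhere constant. It is closed in $\Omega$. Since $\Hm^{n-1}(S) = 0$, we have
\begin{equation}\label{Reduction}
\Sigma_k \subset S \quad \Longrightarrow \quad G_k \text{ has zero or full measure in } \Omega.
\end{equation}
Indeed, in that case $\Omega \backslash \Sigma_k$ is connected and has full measure.

\begin{lem}\label{Count}
Let $\overline{B} \subset \Omega$ be a closed ball whose center $x_0$ is the only point of $f^{-1}(y_0)$ in $\overline{B}$. Let $b_k$ be the ranks of the critical groups of $u - y_0 \cdot x$ at $x_0$. Then
$$\#\left(G_k \cap B \cap f^{-1}(y)\right) = b_k$$
for all $k$ and all generic $y$ near $y_0$. In particular, if $b_k = 0$, then $G_k$ has measure zero in a neighborhood of $x_0$.
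\end{lem}

\begin{proof}
For generic $y$ near $y_0$, the function $w := u - y \cdot x$ has finitely many critical points in $\overline{B}$, all of them interior and regular. At such a point $a$, let $P_a$ be the second-order Taylor polynomial of $w$. Then $\nabla w = \nabla P_a + o(|x-a|)$ and $|\nabla P_a| \geq c|x-a|$. We can therefore use a cutoff function on a very small ball to replace $w$ by $P_a$ near $a$, without creating critical points. After mollifying, we get a smooth Morse function that is arbitrarily close to $w$ in $C^1$ and has the same critical points and indices.

We apply Theorem \ref{Morse} (i) to this function. If the coefficient of $t^k$ in $Q$ were positive, then $m_k$ and $m_{k+1}$ would both be positive, which parity forbids. Thus $Q = 0$ and $m_k = b_k$. The last assertion holds because preimages of null sets are null.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Convex}}]
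Let $x_0 \notin S$. Then $x_0$ is isolated in its fiber, so Lemma \ref{Count} applies. If $b_0 = 0$, then $G_0$ is null near $x_0$. If $b_0 \neq 0$, then by Theorem \ref{Morse} (ii) the sets $G_k$ with $k \geq 1$ are null near $x_0$. In both cases $x_0 \notin \Sigma_0$.

By (\ref{Reduction}) and the hypothesis, $G_0$ has full measure. Hence $D^2u \geq 0$ in the sense of distributions, and $u$ is locally convex. The counterexample for $p < n$ is given in Section \ref{Examples}.
\end{proof}

For other indices, several critical groups of an isolated critical point could a priori be nonzero. We rule this out by a cohomological argument, which has to allow for collapsed continua that accumulate at the point. Below, $H^*_c$ is sheaf cohomology with compact supports, and coefficients are real unless indicated. We refer to \cite{Br} for the sheaf theory and to \cite{HW} for the dimension theory.

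\begin{proof}[{\bf Proof of Theorem \ref{Index}}]
Fix $k$ and $x_0 \notin S$, and write $\chi := \chi_{G_k}$. By (\ref{Reduction}) it suffices to show that $x_0 \notin \Sigma_k$.

Choose a ball $B \Subset \Omega$ centered at $x_0$ and a ball $V$ centered at $f(x_0)$ that misses $f(\partial B)$. Let $D$ be the component of $B \cap f^{-1}(V)$ that contains $x_0$, so that $f : D \rightarrow V$ is proper. We call $(V',\,D')$ \emph{admissible} if $V' \subset V$ is a ball and $D'$ is a component of $D \cap f^{-1}(V')$. Then $f : D' \rightarrow V'$ is also proper.

\vspace{2mm}

{\it Step 1.} We claim that for each admissible pair, the function
$$N'(y) := \#\left(G_k \cap D' \cap f^{-1}(y)\right)$$
is almost everywhere constant on $V'$. If $y \in V' \backslash E$, then its fiber in $D'$ is compact and discrete, hence finite. By properness and Lemma \ref{Count}, $N'$ is almost everywhere constant near $y$. The points of $V'$ near which $N'$ is not almost everywhere constant thus form a relatively closed subset of $E$. This set is $\Hm^{n-1}$-null, so it does not disconnect $V'$, and the claim follows.

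\vspace{2mm}

{\it Step 2.} Let
$$Y := f(\Sigma_k \cap D), \qquad X := D \cap f^{-1}(Y).$$
These sets are closed in $V$ and $D$ respectively. At a regular point the local degree is one, so exactly one of the numbers $b_i$ in Lemma \ref{Count} is nonzero, and the point is not in $\Sigma_k$. Hence $Y$ contains no generic values. It follows that $X$ and $Y$ are null, and that $Y$ has topological dimension at most $n-1$.

Consider the Leray spectral sequence of the proper map $f : X \rightarrow Y$,
$$H^a_c(Y;\,R^jf_*\R) \Rightarrow H^{a+j}_c(X).$$
We claim that
\begin{equation}\label{Vanish}
H_c^{n-1-j}(Y;\,R^jf_*\R) = 0 \quad \text{for } 1 \leq j \leq n-1.
\end{equation}
The stalk of $R^jf_*\R$ at $y$ is the \v{C}ech cohomology $H^j(F)$ of the compact fiber $F = D \cap f^{-1}(y)$. Suppose that all the $j$-dimensional coordinate projections of $F$ are null. Then almost every translate of a fine cubical grid has an $(n-j)$-skeleton that misses $F$, so $F$ can be pushed into the dual $(j-1)$-skeleton by a small displacement. This gives $\dim F \leq j-1$ and $H^j(F) = 0$. Condition (a) of Lemma \ref{Fibers} holds at every point of $V$, by (\ref{Area}) and (\ref{Degree}). The stalks of $R^jf_*\R$ therefore vanish outside $Y_j$. Since $p = 2n-2$ we have $q_j \geq 2j \geq j+1$, and Lemma \ref{Fibers} gives
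$$\Hm^{n-1-j}(Y_j) = 0.$$

The support of a local section of a sheaf is relatively closed. Thus $R^jf_*\R$ is a directed union of subsheaves, each of which vanishes outside a compact subset of $Y_j$. By Szpilrajn's theorem, these compact sets have topological dimension less than $n-1-j$. Since $H^*_c$ commutes with directed unions of sheaves, (\ref{Vanish}) follows. We conclude that the natural map
$$H^{n-1}_c(Y;\,f_*\R) \rightarrow H^{n-1}_c(X)$$
is onto.

\vspace{2mm}

{\it Step 3.} The stalk of $f_*\R$ at $y$ consists of the locally constant functions on the fiber. By properness, it is spanned by the characteristic functions of the sets $D'$ with $(V',\,D')$ admissible and $y \in V'$. Hence $f_*\R$ is a quotient of the direct sum, over admissible pairs, of the constant sheaves on $V' \cap Y$ extended by zero. As $\dim Y \leq n-1$, the functor $H^{n-1}_c(Y;\,\cdot)$ preserves surjections. By Step 2, the space $H^{n-1}_c(X)$ is therefore spanned by classes of the form
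$$f^*\beta, \qquad \beta \in H^{n-1}_c(V' \cap Y),$$
where $\beta$ is pulled back to $D' \cap X$ and extended by zero.

\vspace{2mm}

{\it Step 4.} On each component of $D \backslash X$, the function $\chi$ is almost everywhere constant. It thus defines a linear functional $I(\omega) := \int \chi\,\omega$ on $H^n_c(D \backslash X)$. In the exact sequence
$$H^{n-1}_c(X) \xrightarrow{\ \delta\ } H^n_c(D \backslash X) \longrightarrow H^n_c(D) = \R,$$
the image of $\delta$ consists of all the classes with total integral zero. If we show that $I \circ \delta = 0$, it will follow that $\chi$ takes the same value on all the components of $D \backslash X$. Since $X$ is null, this will give $x_0 \notin \Sigma_k$.

It is enough to check the classes $f^*\beta$ from Step 3. By the same exact sequence for $V'$, the class $\delta\beta \in H^n_c(V' \backslash Y)$ is represented by a smooth form $\omega$ with compact support in $V' \backslash Y$ and $\int \omega = 0$. By naturality, $\delta f^*\beta = f^*\delta\beta$. Each component of $D' \backslash X$ is mapped properly to a component of $V' \backslash Y$. On top cohomology this map acts by its degree, which up to a fixed sign is the number of preimages of a generic point. Therefore
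$$I(\delta f^*\beta) = \pm \int_{V'} N'\,\omega = 0$$
by Step 1, and the proof is complete.
\end{proof}

\section{Examples}\label{Examples}

We first show that the dimension bounds in Theorem \ref{Main} are optimal. The construction combines Ball's example \cite{B} with the maps between Cantor sets of Gehring and V\"ais\"al\"a \cite{GV}. Put $m := n-1$, fix $\gamma$ with $p/n < \gamma < m$, and define
$$\lambda := 2^{-\frac{m}{m-\gamma}}, \qquad \lambda' := \lambda^{\frac{m}{n}}.$$
Both numbers are less than $1/2$, because $\gamma > 1 > m/n$.

Divide $Q := [0,\,1]^m$ into $2^m$ equal cubes, keep in each of them the concentric cube of side $\lambda$, and iterate. This produces a Cantor set $\mathcal{C}$ of dimension $m-\gamma$. Using $\lambda'$ instead produces a Cantor set $\mathcal{C}'$ of dimension $n - \gamma n/m$. Let $\varphi$ be the usual self-similar homeomorphism of $Q$ that maps the cubes of the first construction onto those of the second, and is a radial stretching on the frames around them. Write $d := \operatorname{dist}(\cdot,\,\mathcal{C})$. The part of the $k^{th}$ generation cubes not covered by the next generation has measure at most $\lambda^{\gamma k}$, and on this part
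$$d \approx \lambda^k, \qquad |D\varphi| \approx \lambda^{-k/n}, \qquad \det D\varphi \approx \lambda^{-km/n}.$$
On the interior of $[-1,\,1] \times Q$, define
$$f(x_1,\,x') := \left(x_1\,d(x')^{m/n},\ \varphi(x')\right).$$
Then $\det Df \approx 1$ and $|Df| \leq Cd^{-1/n}$, so $|Df| \in L^p$ because $p/n < \gamma$. The map $f$ is continuous, and it is locally Lipschitz outside the closed $\Hm^{n-1}$-null set $[-1,\,1] \times \mathcal{C}$. Hence $f \in W^{1,p}$.

For each $z \in \mathcal{C}$, the map $f$ sends the segment $(-1,\,1) \times \{z\}$ to a point, and it is not open at the points of this segment with $x_1 \neq 0$. Any set $E$ that satisfies Theorem \ref{Main} (i) thus contains $\{0\} \times \mathcal{C}'$, and so
$$\dim_{\Hm} S \geq n - \gamma, \qquad \dim_{\Hm} E \geq n - \frac{\gamma n}{n-1}.$$
Letting $\gamma$ decrease to $p/n$ shows that both bounds are optimal.

\vspace{2mm}

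We now show that Theorem \ref{Convex} fails for $p < n$, using a staircase laminate as in \cite{FMO}. We need the following standard fact (see \cite{K}, \cite{FMO}). Let $A = \theta A_+ + (1-\theta)A_-$, where $0 < \theta < 1$ and $A_{\pm}$ are symmetric matrices whose difference has rank one. Then on any bounded open set, a quadratic polynomial with Hessian $A$ can be replaced by a piecewise quadratic $C^{1,1}$ function with these properties: it has the same values and gradient on the boundary, it is arbitrarily close to the polynomial in $C^1$, and its Hessian is arbitrarily close to $A_+$ on a fraction $\theta$ of the set and to $A_-$ on almost all of the rest.

For $k \geq 1$ let $A_k := \operatorname{diag}(-k,\,k,\,\dots,\,k)$. Using
$$\pm k = \frac{k+1}{k+2}\,(\pm(k+1)) + \frac{1}{k+2}\,(\mp 1),$$
we change the entries of $A_k$ into those of $A_{k+1}$ one at a time. Each of these $n$ steps splits off a diagonal matrix whose entries have absolute values in $[1,\,k+1]$. This matrix has index $0$ at the first step and index $2$ at the others. Starting from $A_1$, the weight that remains on $A_k$ is $(2/(k+1))^n$.

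We realize these splittings successively in $B_1$, leaving the split-off pieces unchanged. At each step we shift $A_{\pm}$ by the error accumulated so far. We choose the errors in the Hessian to have sum less than $1/2$ in operator norm, and the errors in $C^1$ to be summable. For every $p < n$, the integrals of the $p^{th}$ powers of the Hessians are then bounded by
$$C\sum_{k \geq 1} k^{p-n-1} < \infty.$$
The limit $u$ belongs to $C^1 \cap W^{2,p}(B_1)$ for all $p < n$, and it satisfies $\det D^2u \geq 2^{-n}$ almost everywhere. Its Hessian has index $0$ on one set of positive measure and index $2$ on another, so $u$ is not convex.

\end{document}
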